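\documentclass{amsart}
\usepackage{fullpage,amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}{Example}

\newcommand\ve{\varepsilon}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Pb{{\mathbb P}}
\newcommand\Pa{{\mathcal P}}
\newcommand\St{{\mathcal S}}
\newcommand\X{{\mathcal X}}
\newcommand\Cor{\operatorname{Cor}}

\begin{document}

\title{Stickiness determines the rate of mixing of smooth area preserving maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an arbitrary $C^\infty$ area preserving diffeomorphism of a closed surface on a mixing component of positive area and positive Lyapunov exponent. We prove that, in the polynomial range, its weak Bernoulli rate of mixing equals the rate of decay of the area of the orbits with a small finite time Lyapunov exponent. The same quantity bounds the correlations of H\"older observables. No invariant cone field is required, and nothing is assumed on the shape of the sticky set.
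\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A chaotic orbit of an area preserving map usually alternates between stretches in which nearby orbits separate exponentially and long stretches spent near regular structures, such as parabolic points, boundaries of elliptic islands or cantori. Since the work of Karney \cite{Ka} and of Chirikov and Shepelyansky \cite{CS}, physicists have held these \emph{sticky} stretches responsible for the slow decay of correlations and the anomalous transport observed in Hamiltonian systems. Artuso and Manchein \cite{AM} gave this belief a form that does not refer to the geometry of the phase space. They proposed, with numerical support, that the polynomial rate of mixing can be read from the probability that the Lyapunov exponent, computed over $n$ iterates, falls below a fixed threshold.

The rigorous results concern specific maps. Liverani and Martens \cite{LM} proved the bound $n^{-2}(\ln n)^4$ for a family of symplectic maps of the torus with one neutral fixed point, and asked what happens when the sticky set is more complicated than a point. For the same family Eslami and Liverani \cite{EL} obtained the correct rate, $n^{-3}$, up to logarithms. Pesin, Senti and Shahidi \cite{PSS} built polynomially mixing examples on other surfaces. In these works the sticky set is explicit and the invariant directions are under control from the start. General relations between expansion, large deviations and mixing are known for non-uniformly expanding maps \cite{ALP,Go,AFLV} and for partially hyperbolic diffeomorphisms with a uniformly contracting bundle \cite{AMM}. They do not cover maps whose stable and unstable directions can be tangent. On surfaces, Young towers exist for hyperbolic SRB measures \cite{CLP}, but that construction gives no estimate of the tails. Buzzi, Crovisier and Sarig \cite{BCS2} proved exponential mixing for the measure of maximal entropy of topologically mixing $C^\infty$ surface diffeomorphisms of positive entropy, and they point to \cite{LM} as the reason not to expect the same for SRB measures. The question has gained in interest with the recent proofs that the standard map has positive metric entropy at large parameters \cite{OA,Sl}.

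Here we prove the proposal of \cite{AM} for every $C^\infty$ area preserving diffeomorphism of a closed surface. If the orbits with $\|DT^n\|\le e^{cn}$ occupy an area $O(n^{-\alpha})$ of a mixing chaotic component, for just one $c>0$, then on this component correlations are $O(n^{-\alpha})$. If mixing is measured by the weak Bernoulli coefficients, the converse holds as well. There is no loss in the exponent and no logarithmic loss, in either direction; see Theorems \ref{thm:main} and \ref{thm:cor}. The component may coexist with infinitely many islands and may contain homoclinic tangencies.

The hypothesis is weak: it only says that some vector is expanded, possibly much less than the Lyapunov exponent would predict. It gives no information on angles, on distortion or on the size of the invariant manifolds. The main work is to show that it improves itself. We first prove that, inside an exponentially small square, most of the orbits that expand become typical afterwards. This step uses Yomdin's reparametrizations \cite{Yom} in the spirit of Burguet \cite{Bu}, limits in a space of curves as in Ben Ovadia and Burguet \cite{BB}, and the uniqueness theorem for SRB measures of \cite{RHTU,BCS1}. The resulting estimate has no rate. Nevertheless it shows that two distant atypical stretches are much less likely than one, and an induction on scales turns this into sharp large deviation bounds. From there we follow the route of \cite{BCS2}, through Pesin blocks and Sarig's coding, and conclude by coupling.

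Section \ref{sec:results} states the results. Section \ref{sec:curves} describes a subdivision procedure for curves, which is used in section \ref{sec:cells} to prove the equidistribution of small squares. Section \ref{sec:ld} contains the induction on scales. In section \ref{sec:pesin} we estimate the returns to a Pesin block, and in section \ref{sec:decay} we deduce the upper bounds on mixing. The converse is proved in section \ref{sec:lower}, which closes with a remark on what is left open.

\section{The systems and the results}
\label{sec:results}

Let $M$ be a closed connected Riemannian surface with area $m$, $m(M)=1$, and let $T$ be a $C^\infty$ diffeomorphism of $M$ preserving $m$. We write
\[
S_nf:=\sum_{j=0}^{n-1}f\circ T^j,\qquad \ell_n:=\ln\|DT^n\|,
\]
and we fix $R\ge1$ with $\ell_1\le R$. Since $|\det DT|=1$ and $\ell_n$ is subadditive, for all $n,L\ge1$,
\begin{equation}\label{eq:basic}
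0\le\ell_n\le Rn,\qquad \ln\|DT^{-n}\|=\ell_n\circ T^{-n},\qquad \ell_n\le L^{-1}S_n\ell_L+2RL .
\end{equation}

A \emph{chaotic sea} is an ergodic measure $\mu$, obtained by restricting $m$ to an invariant set of positive area and normalizing, whose Lyapunov exponent $\lambda=\lim n^{-1}\mu(\ell_n)$ is positive. By Pesin theory \cite{Pe2}, chaotic seas exist precisely when $T$ has positive metric entropy. Each of them has entropy $\lambda$ and splits into finitely many pieces that are mixing for a power of $T$. \emph{From now on $\mu$ is a mixing chaotic sea.} For $c>0$ the \emph{sticky set} at time $n$ is
\[
\St_n(c):=\{x\in M\;:\;\|D_xT^n\|\le e^{cn}\}.
\]

A finite partition $\Pa$ of $M$ is \emph{tame} if the $t$-neighborhood of the boundaries of its atoms has area $O(t)$. Smooth triangulations are tame. With $\Pa_i^j:=\bigvee_{k=i}^jT^{-k}\Pa$, the weak Bernoulli (or $\beta$-mixing) coefficients are
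\[
\beta_\Pa(n):=\sup_{k\ge0}\ \frac12\sum_{A\in\Pa_{-k}^0}\ \sum_{B\in\Pa_n^{n+k}}|\mu(A\cap B)-\mu(A)\mu(B)| .
\]
Finally, a \emph{rate} is a positive sequence $\rho_n$ that is regularly varying with a negative index $-\alpha$. This means that $\rho_{\lfloor\theta n\rfloor}/\rho_n\to\theta^{-\alpha}$ for all $\theta>0$. For instance $n^{-\alpha}(\ln n)^\gamma$ is a rate.

\begin{thm}\label{thm:main}
For each rate $\rho_n$ the following are equivalent.
\begin{enumerate}[\rm(a)]
\item $\mu(\St_n(c))=O(\rho_n)$ for some $c>0$.
\item $\mu\{|\ell_n-\lambda n|>\ve n\}=O(\rho_n)$ for every $\ve>0$.
\item $\beta_\Pa(n)=O(\rho_n)$ for every tame partition $\Pa$.
\end{enumerate}
Moreover, let $c\in(0,\lambda)$ and let $\Pa$ be a tame partition of small enough diameter. Then
\begin{equation}\label{eq:exponents}
\liminf_{n\to\infty}\frac{-\ln\beta_\Pa(n)}{\ln n}=\liminf_{n\to\infty}\frac{-\ln\mu(\St_n(c))}{\ln n}\in[0,\infty],
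\end{equation}
and $\mu(\St_n(c))\asymp\rho_n$ implies $\beta_\Pa(n)\asymp\rho_n$.
\end{thm}

Set $\Cor_n(f,g):=\mu(f\cdot g\circ T^n)-\mu(f)\mu(g)$.

\begin{thm}\label{thm:cor}
If {\rm(a)} holds, then for each $\gamma\in(0,1]$ there are $C,\kappa>0$ such that, for all $\gamma$-H\"older functions $f,g$ and all $n\geq 1$,
\begin{equation}\label{eq:cor}
|\Cor_n(f,g)|\le C\rho_n\|f\|_\infty\|g\|_\infty+Ce^{-\kappa n}\|f\|_{C^\gamma}\|g\|_{C^\gamma}.
\end{equation}
Conversely, \eqref{eq:cor} implies that $\mu\{\max_{k\le n}\ell_k\le cn\}=O(\rho_n)$ for some $c>0$.
\end{thm}

\begin{cor}[Normal transport]\label{cor:clt}
If {\rm(a)} holds with $\sum\rho_n<\infty$, then for every H\"older function $f$ the variables $n^{-1/2}(S_nf-n\mu(f))$ converge in law to a centered, possibly degenerate, Gaussian.
\end{cor}

\begin{exmp}
Let $T(x,y)=(x+h(x)+y,\,h(x)+y)$ on the torus, with $h'\ge0$. This is the family of \cite{LM}, with no condition on the zero set of $h'$. Each entry of $DT$ is at least the corresponding entry of the identity, so $\ell_n$ is nondecreasing in $n$. Hence, on any mixing chaotic sea, \eqref{eq:cor} is equivalent to {\rm(a)--(c)}.
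\end{exmp}

\begin{exmp}
For the standard map the increments of the momentum form a smooth observable. Thus in a mixing chaotic sea the momentum obeys the central limit theorem as soon as $\mu(\St_n(c))=O(n^{-\alpha})$ for some $c>0$ and $\alpha>1$.
\end{exmp}

The proofs rest on a statement that needs no assumption on the sticky set. Fix finitely many smooth embeddings $[0,1]^2\to M$ whose images cover $M$. A \emph{cell of side $s$} is the image, under one of them, of a square of side $s$ parallel to the axes. Given a continuous function $\psi$ and $\ve,N>0$, we call a point $x$ \emph{typical from time $n$} if, for all $j\ge i\ge n$,
\begin{equation}\label{eq:typical}
|\ell_{j-i}(T^ix)-(j-i)\lambda|+|S_{j-i}\psi(T^ix)-(j-i)\mu(\psi)|\le\ve j+N .
\end{equation}

\begin{thm}\label{thm:cells}
For each continuous $\psi$ and all $c,\ve,\eta>0$ there are $N,\kappa,C>0$ such that, for every $n$ and every cell $Q$ whose side lies in $[e^{-cn/4},\kappa]$,
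\[
\mu\{x\in Q\setminus\St_n(c)\;:\;x\text{ is not typical from time }n\}\le\eta\,\mu(Q)+Ce^{-\kappa n}m(Q).
\]
\end{thm}

\begin{rem}\label{rem:max}
The letter $C$ denotes constants that may change from line to line. They may depend on the data that have been fixed, but never on the time parameter. We will use the following fact about rates. Suppose that $|\Psi_{n+1}-\Psi_n|\le C$ and $\mu\{\Psi_n>bn\}=O(\rho_n)$ for some $b\in\R$. Then, for each $b'>b$,
\[
\mu\{\Psi_j>b'j\text{ for some }j\ge n\}=O(\rho_n).
\]
Indeed, it suffices to check the times $\lfloor\theta^in\rfloor$, with $\theta>1$ close to one, and $\sum_{i\geq 0}\rho_{\lfloor\theta^in\rfloor}=O(\rho_n)$.
\end{rem}

\section{Subdivision of curves}
\label{sec:curves}

In this section and in the next we fix $c\in(0,R]$; for larger $c$ Theorem \ref{thm:cells} is empty. Embed $M$ isometrically in $\R^d$. Composing with the nearest point projection, we regard the powers of $T$ as smooth maps defined near $M$. This does not change the norm of their derivatives on $M$. Choose an integer $r\ge16R/c$, and then $p$ so large that
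\[
q:=\lceil2e^{Rp/r}\rceil\le e^{cp/8}.
\]
Set $F:=T^p$. Let $A\ge1$ be such that the supremum on $[0,1]$ of any $\R^d$-valued polynomial of degree less than $r$ is at most $A$ times its supremum on either half of $[0,1]$. Set $\tau:=(8\sqrt d\,A)^{-1}$.

Given a small $\delta>0$, a curve $\sigma:[0,1]\to M$ is \emph{admissible} if $\sigma^{(r-1)}$ is Lipschitz and
\[
\|\sigma'\|_\infty\le\delta,\qquad\|\sigma^{(r)}\|_\infty\le\tau\delta .
\]
By interpolation the intermediate derivatives are $O(\delta)$. Hence the set $\X$ of admissible curves is compact in the $C^{r-1}$ topology. We call $\sigma\in\X$ \emph{long} if $\|\sigma'\|_\infty\ge\delta/(4A)$. We denote by $\nu_\sigma$ the image of Lebesgue measure under $\sigma$, and by $\iota_J$ the increasing affine map from $[0,1]$ onto an interval $J$.

\begin{lem}\label{lem:zeros}
The derivative of a long curve has finitely many zeros.
\end{lem}
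\begin{proof}
Suppose that $\sigma'$ has $r-1$ zeros. By Rolle's theorem each coordinate of each of $\sigma',\dots,\sigma^{(r-1)}$ vanishes somewhere. Integrating, $\|\sigma'\|_\infty\le\sqrt d\,\tau\delta=\delta/(8A)$.
\end{proof}

\begin{lem}\label{lem:subdiv}
If $\delta$ is small enough, then for each $\sigma\in\X$ there is a partition of $[0,1]$ into intervals $J$ such that $e^{-2Rp}\le|J|\le q^{-1}$, the curves $F\circ\sigma\circ\iota_J$ are admissible, and they are long whenever $|J|<q^{-1}$.
\end{lem}
\begin{proof}
By the chain rule, for small $\delta$,
\[
\|(F\circ\sigma)^{(r)}\|_\infty\le e^{Rp}\tau\delta+C\delta^2\le q^r\tau\delta .
\]
Cut $[0,1]$ into $q$ equal intervals. On each of them, and on each of their subintervals, the reparametrized curve satisfies the bound on the $r$-th derivative. Now keep bisecting every interval on which the first derivative of the reparametrized curve exceeds $\delta$ somewhere. Since $\|(F\circ\sigma)'\|_\infty\le e^{Rp}\delta$, only intervals longer than $e^{-Rp}$ are bisected. This gives the bounds on $|J|$.

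If $|J|<q^{-1}$, then $F\circ\sigma\circ\iota_J$ is one half of a curve $\gamma$ with $\|\gamma'\|_\infty>\delta$ and $\|\gamma^{(r)}\|_\infty\le\tau\delta$. The function $\gamma'$ is within $\tau\delta$ of its Taylor polynomial of degree $r-2$. So its supremum on either half of $[0,1]$ is at least $(1-\tau)\delta/A-\tau\delta\ge\delta/(2A)$. The reparametrization divides this by two.
\end{proof}

We fix such a $\delta$, and one such partition for each $\sigma$. Given $\sigma\in\X$, choose $t$ uniformly in $[0,1]$; we denote the probability by $\Pb$. Repeated use of Lemma \ref{lem:subdiv} yields intervals $[0,1]=J_0\supset J_1\supset\cdots$ containing $t$, and admissible curves
\[
\sigma_k:=F^k\circ\sigma\circ\iota_{J_k}.
\]
Conditionally on $J_k$, the parameter $t$ is uniform in $J_k$. Therefore the point $F^k\sigma(t)$ has conditional law $\nu_{\sigma_k}$, and the subsequent evolution is a copy of the process started from $\sigma_k$. The numbers $a_k:=-\ln|J_k|$ satisfy
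\begin{align}
&\ln q\le a_k-a_{k-1}\le2Rp,\quad\text{and $\sigma_k$ is long if }a_k-a_{k-1}>\ln q,\label{eq:incr}\\
&|(F^k\circ\sigma)'(t)|\le\delta e^{a_k},\label{eq:growth}\\
&\|(F^{-j}\circ\sigma_k)'\|_\infty\le\delta e^{-(a_k-a_{k-j})}\qquad(0\le j\le k).\label{eq:back}
\end{align}
The last inequality holds because $F^{-j}\circ\sigma_k$ is the restriction of $\sigma_{k-j}$ to an interval of length $|J_k|/|J_{k-j}|$, reparametrized.

\section{Equidistribution of small cells}
\label{sec:cells}

Here we prove Theorem \ref{thm:cells}. Fix $\psi$, $\ve$ and $\eta\in(0,\frac12)$. The \emph{basin} of an invariant measure $\nu$ is the set of points whose forward empirical measures converge to $\nu$. If the basin has positive area, then $\nu$ is the normalized restriction of $m$ to it, because this restriction is invariant and all its Birkhoff averages are those of $\nu$. Let $Y$ be the basin of $\mu$, so that $\mu=m(\cdot\cap Y)/m(Y)$, and let $Z$ be the support of $\mu$.

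We call a point \emph{regular} if it is Lyapunov regular, its forward and backward empirical measures converge to the same ergodic measure, and its exponents are those of this measure. Regular points have full measure for every invariant measure. We need two known facts.

\begin{enumerate}
\item[(P)] \emph{Stable manifolds and absolute continuity} (\cite{Pe1}, \cite[Chapter 8]{BP}). Let $\sigma$ be a $C^2$ curve and $K_0\subset[0,1]$ a set of positive measure. Suppose that for $t\in K_0$ the point $\sigma(t)$ is regular with exponents $\pm\lambda'$, $\lambda'>0$, and $\sigma'(t)\notin E^s$. For each small $\ve'>0$ there is a compact $K\subset K_0$, with $|K_0\setminus K|<\ve'$, such that $T^j$ contracts the tangent vectors to the local stable manifolds through $\sigma(K)$ by a factor at most $Ce^{-(\lambda'-\ve')j}$. The union $W$ of these manifolds has positive area, and
\[
\liminf\nu_{\tilde\sigma}(W)\ge|K|\qquad\text{as }\tilde\sigma\to\sigma\text{ in }C^2 .
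\]
The last assertion expresses that, on a Pesin set, the Jacobian of the stable holonomy tends to one as the two transversals approach each other.
\item[(U)] \emph{Uniqueness} (\cite[\S1.3]{BCS1}, after \cite{RHTU}). A transitive compact invariant set of a smooth surface diffeomorphism supports at most one ergodic hyperbolic SRB measure. Since $Z$ is transitive, $\mu$ is the only chaotic sea carried by $Z$.
\end{enumerate}

Let $\Gamma_N$ be the set of points of $Y$ that satisfy \eqref{eq:typical} for all $j\ge i\ge0$. These sets increase with $N$. We call a curve $\sigma$ \emph{$N$-good} if $\nu_\sigma(\Gamma_N)\ge1-\eta$.

\begin{lem}\label{lem:open}
Let $\sigma\in\X$. Suppose that, for almost every $t$, the point $\sigma(t)$ is regular, belongs to $Y$, and $\sigma'(t)\notin E^s$. Then for some $N$ all the curves in a neighborhood of $\sigma$ are $N$-good.
\end{lem}
\begin{proof}
Let $\ve'\le\min\{\ve/6,\eta/3\}$ and choose $L$ with $\mu(\ell_L)\le(\lambda+\ve')L$. By Egorov's theorem there is a set $K_0$ of parameters as in the hypothesis, with $|K_0|>1-\ve'$, such that the Birkhoff averages of $\psi$ and $\ell_L$ converge uniformly on $\sigma(K_0)$. Let $K$ and $W$ be given by (P). Then $W\subset Y$, and these averages converge uniformly on $W$. Using \eqref{eq:basic} we get, for $y\in W$ and $0\le i\le j$,
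\[
|S_{j-i}\psi(T^iy)-(j-i)\mu(\psi)|\le2\ve'j+C,\qquad\ell_{j-i}(T^iy)\le(j-i)\lambda+3\ve'j+C .
\]
The contraction of the stable direction and the conservation of area give $\ell_j(y)\ge(\lambda-\ve')j-C$. Hence
\[
\ell_{j-i}(T^iy)\ge\ell_j(y)-\ell_i(y)\ge(j-i)\lambda-4\ve'j-C .
\]
So $W\subset\Gamma_N$ for some $N$. As $|K|>1-\eta$, the lemma follows from (P).
\end{proof}

For the process started from $\sigma\in\X$, let $E_N$ be the event
\[
a_N\ge cpN/4,\qquad\sigma_N\text{ meets }Z,\qquad\text{none of }\sigma_1,\dots,\sigma_N\text{ is $N$-good}.
\]
It depends only on $J_N$.

\begin{lem}\label{lem:block}
For each $\eta'>0$ there is $N$ such that $\Pb(E_N)\le\eta'$ for all $\sigma\in\X$.
\end{lem}
\begin{proof}
Otherwise, for every $N$ there is an initial curve $\sigma^N$ for which $\Pb(E_N)>\eta'$. Call $k\ge1$ a \emph{Pliss time} if $a_k-a_{k-j}\ge cpj/6$ for $0\le j\le k$. By Pliss' lemma and \eqref{eq:incr}, on $E_N$ there are at least $cN/(24R)$ Pliss times in $[1,N]$. Let $H_k$ be the event that $k$ is a Pliss time and $\sigma_k$ is not $N$-good. It depends only on $J_k$. Using the process started from $\sigma^N$, define two measures on $\X$:
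\[
P_N:=\frac1N\sum_{k=1}^N\Pb(\sigma_k\in\cdot\,),\qquad P_N':=\frac1N\sum_{\sqrt N\le k\le N}\Pb(\{\sigma_k\in\cdot\,\}\cap H_k).
\]
Along a subsequence they converge to measures $P$ and $P'$ with $P'\le P$. The measure $\bar\mu:=\int\nu_\sigma\,dP$ is the limit of $\frac1N\sum_{k=1}^NF^k_*\nu_{\sigma^N}$, so it is $F$-invariant. It is thus dominated by a finite $T$-invariant measure, and $\bar\mu$-almost every point is regular.

Since $cp/6>\ln q$, by \eqref{eq:incr} and \eqref{eq:back} every curve $\sigma$ in the support of $P'$ is long and satisfies
\begin{equation}\label{eq:unstable}
\|(F^{-j}\circ\sigma)'\|_\infty\le\delta e^{-cpj/6}\qquad\text{for all }j\ge0 .
\end{equation}
Next, on $E_N$ the interval $J_N$ contains a parameter that $\sigma^N$ maps into $Z$. So, for $k\le N-\sqrt N$, the point $F^k\sigma^N(t)$ is within $\delta|J_N|/|J_k|\le\delta2^{-\sqrt N}$ of $Z$. The measure $\int\nu_\sigma\,dP_N'$ is $N^{-1}$ times the sum over $k$ of the laws of $F^k\sigma^N(t)$ restricted to $H_k$. Therefore it gives mass at least $\eta'c/(24R)-o(1)$ to the $\delta2^{-\sqrt N}$-neighborhood of $Z$. Passing to the limit, $\int\nu_\sigma(Z)\,dP'>0$.

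We can thus choose $\sigma$ in the support of $P'$ such that $\nu_\sigma(Z)>0$ and $\nu_\sigma$-almost every point is regular. By \eqref{eq:unstable} the backward orbits of the points of $\sigma$ are asymptotic to each other. Hence all the regular points of $\sigma$ have the same empirical measure $\nu$, and $\nu(Z)=1$ because some of them lie in $Z$. By Lemma \ref{lem:zeros} and \eqref{eq:unstable}, for almost every $t$ the vector $\sigma'(t)$ is nonzero and is exponentially contracted in the past. So $\nu$ has a positive exponent, the other exponent is its opposite, and $\sigma'(t)\in E^u$. By (P) the basin of $\nu$ has positive area, so $\nu$ is a chaotic sea. By (U), $\nu=\mu$.

Lemma \ref{lem:open} now provides $N_0$ and an open neighborhood of $\sigma$ made of $N_0$-good curves. This neighborhood has positive $P_N'$ measure for arbitrarily large $N$. But $P_N'$ is carried by curves that are not $N$-good, a contradiction.
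\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cells}]
Let $\vartheta:=c/(8R)$, and let $N$ be given by Lemma \ref{lem:block} with $\eta'=4^{-1/\vartheta}$. It suffices to consider large $n$. If $\kappa$ is small, the horizontal and vertical segments of $Q$ are admissible curves. If $x\in Q\setminus\St_n(c)$, then one of the two segments through $x$, say $\sigma$ with $\sigma(t)=x$, satisfies
\begin{equation}\label{eq:grown}
|(T^n\circ\sigma)'(t)|\ge C^{-1}e^{3cn/4}.
\end{equation}
Fix a segment $\sigma$. Let $I$ be the set of $t$ such that \eqref{eq:grown} holds, $\sigma(t)\in Z$, and $\sigma(t)$ is not typical from time $n$. We claim that
\begin{equation}\label{eq:segment}
|I|\le2\eta\,\nu_\sigma(Y)+Ce^{-\kappa n}.
\end{equation}

Let $L:=\lfloor n/(pN)\rfloor$ and divide the first $LN$ steps of the process into $L$ blocks of length $N$. For $t\in I$ and large $n$, \eqref{eq:growth} and \eqref{eq:grown} give $a_{LN}\ge cpLN/2$. By \eqref{eq:incr}, the sequence $a_k$ then grows by at least $cpN/4$ in at least $\vartheta L$ blocks. Moreover, all the curves $\sigma_k$ meet $Z$. So, if none of $\sigma_1,\dots,\sigma_{LN}$ is $N$-good, at least $\vartheta L$ blocks realize the event $E_N$. Each block does so with probability at most $\eta'$, conditionally on the previous ones. Hence this part of $I$ has measure at most $2^L(\eta')^{\vartheta L}=2^{-L}$.

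For the other parameters, consider the first $k\in[1,LN]$ such that $\sigma_k$ is $N$-good. The corresponding intervals $J_k$ are disjoint. If $F^k\sigma(t)\in\Gamma_N$, then $\sigma(t)$ belongs to $Y$ and is typical from time $n$, because $pk\le n$. Thus on each of these intervals $|I\cap J_k|\le\eta|J_k|$, while $|\sigma^{-1}(Y)\cap J_k|\ge(1-\eta)|J_k|$. Summing over the intervals proves \eqref{eq:segment}.

Finally we integrate \eqref{eq:segment} over both families of segments. The densities of $m$ in the charts are bounded above and below, and $\mu(Z)=1$. So we obtain the theorem with $C_0\eta$ in place of $\eta$, where $C_0$ depends only on the charts. This suffices, since $\eta$ is arbitrary.
\end{proof}

\section{Large deviations}
\label{sec:ld}

In sections \ref{sec:ld}--\ref{sec:decay} we assume (a). By Remark \ref{rem:max} and \eqref{eq:basic}, after decreasing $c$,
\begin{equation}\label{eq:hyp}
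\mu\{\min(\|DT^j\|,\|DT^{-j}\|)\le e^{cj}\text{ for some }j\ge n\}=O(\rho_n).
\end{equation}
Let $u:=\ln\|DT|_{E^u}\|$. This function is defined $\mu$-almost everywhere, $|u|\le R$ and $\mu(u)=\lambda$. Our goal is the following.

\begin{prop}\label{prop:ld}
Let $\phi$ be a Lipschitz function with $\mu(\phi)=0$, or let $\phi=\pm(u-\lambda)$. Then $\mu\{S_n\phi>\ve n\}=O(\rho_n)$ for every $\ve>0$.
\end{prop}

This gives the implication (a)$\Rightarrow$(b). Indeed $S_nu\le\ell_n\le L^{-1}S_n\ell_L+2RL$, the function $\ell_L$ is Lipschitz, and $L^{-1}\mu(\ell_L)\to\lambda$.

\subsection{Smoothing the unstable expansion}
The function $u$ is only measurable, so we first approximate its Birkhoff sums. Let $L_0:=\lceil2R/c\rceil$. Define $\Phi_k:=S_k\phi$ if $\phi$ is Lipschitz, and
\[
\Phi_k:=\pm\left[(\ell_{(L_0+1)k}-\ell_{L_0k})\circ T^{-L_0k}-\lambda k\right]\qquad\text{if }\phi=\pm(u-\lambda).
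\]
In both cases there is $C_1>0$ such that $\Phi_k$ has Lipschitz constant at most $e^{C_1k}$.

\begin{lem}\label{lem:smooth}
We have $\mu\{|S_k\phi-\Phi_k|>1\}=O(\rho_k)$.
\end{lem}
\begin{proof}
Only $\phi=\pm(u-\lambda)$ needs a proof. Let $L:=L_0k$. By \eqref{eq:hyp} we may assume that $x$ is regular and that $B_j:=D_xT^{-j}$ has norm at least $e^{cj}$ for all $j\ge L$. Let $e_j$ be a unit vector most contracted by $B_j$. For any unit vector $v$ we have $\sin\angle(v,e_j)\le|B_jv|/\|B_j\|$. Taking $v=e_{j-1}$ gives $\sin\angle(e_{j-1},e_j)\le Ce^{-2cj}$ for $j>L$. Taking $v\in E^u(x)$ shows that the direction of $e_j$ tends to $E^u(x)$. Hence $\angle(e_L,E^u(x))\le Ce^{-2cL}$.

The operator $B_L^{-1}/\|B_L^{-1}\|$ is within $e^{-2cL}$ of an operator of norm one whose image is spanned by $e_L$. Therefore
\[
\left|\frac{\|D_xT^k\,B_L^{-1}\|}{\|B_L^{-1}\|}-e^{S_ku(x)}\right|\le Ce^{Rk-2cL}\le Ce^{-3Rk}.
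\]
Since $e^{S_ku(x)}\ge e^{-Rk}$, the logarithms of the two terms differ by less than one for large $k$.
\end{proof}

\subsection{Two distant deviations}
Fix $\ve>0$ and set, for $s>0$,
\[
G_k(s):=\mu\{S_k\phi>(\ve+s)k\}.
\]

\begin{lem}\label{lem:two}
There is an integer $K_0$ with the following property. For all $K>K_0$ and $\eta>0$ there is $C$ such that, for all large $k$, all $s\ge6/k$ and all integers $i$ with $K_0\le|i|\le K$,
\[
\mu\{S_k\phi>(\ve+s)k,\ \ S_k\phi\circ T^{ik}>\ve k\}\le\eta\,G_k(s/2)+C\rho_k .
\]
\end{lem}
\begin{proof}
Fix an integer $K_1>8C_1/c$, and set $K_0:=K_1+L_0+1$ and $n:=K_1k$. Divide each chart into cells of side $1/\lceil e^{2C_1k}\rceil$. For large $k$ this side is at least $e^{-cn/4}$, and $\Phi_k$ oscillates by at most one on each cell. Let $\mathcal Q$ be the family of cells on which $\Phi_k$ somewhere exceeds $(\ve+s)k-1$. The cells have bounded overlap. So, by Lemma \ref{lem:smooth},
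\begin{equation}\label{eq:family}
\sum_{Q\in\mathcal Q}\mu(Q)\le C_2\,\mu\{\Phi_k>(\ve+s)k-2\}\le C_2\,G_k(s/2)+C\rho_k,
\end{equation}
where $C_2$ is the number of charts.

Let $x$ belong to the set we want to measure. By \eqref{eq:hyp} and Lemma \ref{lem:smooth}, after discarding a set of measure $O(\rho_k)$ we have $\|D_xT^{\pm n}\|>e^{cn}$, the point $x$ lies in a cell of $\mathcal Q$, and $\Phi_k(T^{ik}x)>\ve k-1$.

Suppose $i>0$. Apply Theorem \ref{thm:cells} with $\eta/C_2$ in place of $\eta$ and $\ve/(4(K+L_0))$ in place of $\ve$. We take $\psi=\phi$ if $\phi$ is Lipschitz, and $\psi=0$ otherwise. The number $\Phi_k(T^{ik}x)$ is a signed sum of at most two of the differences in \eqref{eq:typical}, for time intervals contained in $[n,(K+1)k]$. If $x$ were typical from time $n$, we would have, for large $k$,
\[
\Phi_k(T^{ik}x)\le2(\ve k/4+N)\le\ve k-1 .
\]
So $x$ is not typical from time $n$. Summing the bound of Theorem \ref{thm:cells} over $\mathcal Q$ and using \eqref{eq:family} gives the lemma.

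If $i<0$, the time intervals lie in $[-(K+L_0)k,-n]$. We argue in the same way, applying Theorem \ref{thm:cells} to $T^{-1}$. This is possible because, by \eqref{eq:basic}, the norm of the derivative over a time interval is the same in both directions.
\end{proof}

\subsection{Induction on scales}
\begin{proof}[Proof of Proposition \ref{prop:ld}]
Let $K>K_0$ and $X_i:=k^{-1}S_k\phi\circ T^{ik}$ for $0\le i<K$. Suppose that the average of the $X_i$ exceeds $\ve+s$, and let $X_{i_*}$ be the largest of them. Then $X_{i_*}>\ve+s$, and there are two possibilities. The first is that $X_i>\ve$ for some $i$ with $|i-i_*|\ge K_0$. Otherwise at most $2K_0$ of the $X_i$ exceed $\ve$, and then $s<\frac{2K_0}K(X_{i_*}-\ve)$. By Lemma \ref{lem:two}, for large $k$ and $s\ge6/k$,
\begin{equation}\label{eq:recursion}
G_{Kk}(s)\le K\,G_k\Big(\frac{Ks}{2K_0}\Big)+K^2\eta\,G_k(s/2)+C\rho_k .
\end{equation}
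Define
\[
A_k:=\sup_{s>0}\frac{s^{\alpha+2}G_k(s)}{\rho_k}.
\]
This is finite, since $G_k(s)=0$ for $s\ge\|\phi\|_\infty$. For large $k$ we have $\rho_k\le2K^\alpha\rho_{Kk}$. We multiply \eqref{eq:recursion} by $s^{\alpha+2}/\rho_{Kk}$ when $6/k\le s\le\|\phi\|_\infty$. For $s<6/k$ we use $G_{Kk}\le1$ and $k^{-\alpha-2}=O(\rho_{Kk})$. The result is
\[
A_{Kk}\le\left[\frac{2(2K_0)^{\alpha+2}}K+2^{\alpha+3}K^{\alpha+2}\eta\right]A_k+C .
\]
Choose first $K$ and then $\eta$ so that the bracket is at most $\frac12$. Then $A_k$ is bounded along a sequence $k=K^jk_0$. In particular $\mu\{S_k\phi>2\ve k\}=O(\rho_k)$ along this sequence.

For a general large $n$, fix $\theta\in(0,1)$ with $\theta\|\phi\|_\infty\le\ve$, and choose $k$ in the sequence with $\theta n/K\le k\le\theta n$. Cut $[0,n)$ into at most $K/\theta$ blocks of length $k$ and a shorter remainder. If $S_n\phi>3\ve n$, then the sum over one of the blocks exceeds $2\ve k$. Since $\rho_k=O(\rho_n)$ and $\ve$ is arbitrary, the proposition follows.
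\end{proof}

\section{Returns to a Pesin block}
\label{sec:pesin}

An \emph{$\ve$-Pesin block} is a Borel set $\Lambda$ of regular points of $Y$ for which there is $C$ such that, for all $y\in\Lambda$, $n\in\Z$ and $k\ge0$,
\begin{equation}\label{eq:pesin}
\max\left\{\|DT^{-k}|_{E^u(T^ny)}\|,\ \|DT^k|_{E^s(T^ny)}\|\right\}\le Ce^{-(\lambda-\ve)k+\ve|n|}.
\end{equation}

\begin{prop}\label{prop:pesin}
For each $\ve>0$ there is an $\ve$-Pesin block $\Lambda$ such that
\[
\mu\left\{x\;:\;\#\{0\le i<n: T^ix\in\Lambda\}<\tfrac34n\right\}=O(\rho_n).
\]
\end{prop}
\begin{proof}
Let $\zeta:=\ve/144$. For $L\ge1$ set $w^+:=(\lambda-L^{-1}S_Lu)_+$. Since $S_Lu\le\ell_L$,
\[
w^+\le(\lambda-L^{-1}S_Lu)+(L^{-1}\ell_L-\lambda)_+ .
\]
The Birkhoff sums of the first term differ from $\lambda n-S_nu$ by at most $2RL$. The second term is Lipschitz, and its mean tends to zero as $L\to\infty$ by Kingman's theorem. Hence, for large $L$, Proposition \ref{prop:ld} gives $\mu\{S_nw^+>\zeta n/2\}=O(\rho_n)$. Let $w^-$ be the same function built from $T^{-1}$, which also satisfies (a). Set
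\[
\Psi_k:=\sum_{|j|\le k}(w^++w^-)\circ T^j .
\]
By Remark \ref{rem:max}, outside a set of measure $O(\rho_n)$,
\begin{equation}\label{eq:psi}
\Psi_k(x)\le3\zeta k\qquad\text{for all }k\ge n .
\end{equation}

Let $\Lambda$ be the set of regular points $y\in Y$ such that $\Psi_k(y)\le\frac\ve2(2k+1)$ for all $k\ge0$. For $y\in\Lambda$,
\[
\begin{split}
\ln\|DT^{-k}|_{E^u(T^ny)}\|=-S_ku(T^{n-k}y)&\le-\lambda k+S_kw^+(T^{n-k}y)+2RL\\
&\le-\lambda k+\Psi_{|n|+k}(y)+2RL .
\end{split}
\]
The stable direction is treated in the same way with $w^-$. So \eqref{eq:pesin} holds.

Now let $x\in Y$ be regular and satisfy \eqref{eq:psi}, and let $0\le i<n$. For $k\ge n$ we have $\Psi_k(T^ix)\le\Psi_{2k}(x)\le\ve k$. So $T^ix\notin\Lambda$ only if $\Psi_k(T^ix)>\frac\ve2(2k+1)$ for some $k<n$. By the Hardy--Littlewood maximal inequality on $\Z$, the number of such $i$ is at most $\frac6\ve\Psi_{2n}(x)\le36\zeta n/\ve=n/4$.
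\end{proof}

\section{Decay of correlations}
\label{sec:decay}

We use the following known description of $\mu$. It does not depend on hypothesis (a).

\begin{thm}[\cite{Sa1,Sa2,BS,BCS1,BCS2}]\label{thm:coding}
There are $\ve>0$, $\theta\in(0,1)$, an irreducible two-sided countable Markov shift $\Sigma$, a map $\pi:\Sigma\to M$ semiconjugating the shift to $T$, and a shift invariant probability $\hat\mu$ with $\pi_*\hat\mu=\mu$, such that the following hold.
\begin{enumerate}[\rm(i)]
\item If $\omega_i=\omega_i'$ for $|i|\le k$, then $d(\pi\omega,\pi\omega')\le C\theta^k$.
\item For every $\ve$-Pesin block $\Lambda$ there is a finite set $B$ of symbols such that $\omega_0\in B$ for $\hat\mu$-almost every $\omega\in\pi^{-1}\Lambda$.
\item The conditional law $G(\cdot|\omega)$ of $\omega_{-1}$, given $(\omega_i)_{i\ge0}$, is positive on every symbol that may precede $\omega_0$. Moreover $G(\cdot|\omega)\le e^{C\theta^k}G(\cdot|\omega')$ whenever $\omega_i=\omega_i'$ for $0\le i\le k$, $k\ge0$.
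\end{enumerate}
\end{thm}

The coding and (i) are due to Sarig \cite{Sa1}; for irreducibility see \cite{BCS1}. Property (ii) comes from the inverse theorem and the local finiteness in \cite{Sa1}. It is isolated in \cite{BCS2} as the \emph{bornological} property of the coding. As for (iii), by Pesin's formula and Ruelle's inequality $\hat\mu$ is an equilibrium state of the geometric potential, which is bounded and H\"older on $\Sigma$. Then (iii) is the structure theorem of \cite{BS}, in the form given in \cite[\S3 and \S5.2]{Sa2}.

The shift may have a period $p_0>1$. Let $\hat\mu_0$ be the normalized restriction of $\hat\mu$ to any cyclic class. The measure $\pi_*\hat\mu_0$ is $T^{p_0}$-invariant and at most $p_0\mu$. Since $\mu$ is mixing, $\pi_*\hat\mu_0=\mu$. The next lemma is a coupling argument of a classical kind, compare \cite{You}.

\begin{lem}\label{lem:coupling}
Under $\hat\mu_0$, the joint law of $(\omega_i)_{i\le j-n}$ and $(\omega_i)_{i\ge j}$ is within $O(\rho_n)$ of the product of its marginals in total variation, uniformly in $j$.
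\end{lem}
\begin{proof}
Changing the cyclic class, we may take $j=0$. Let $\Lambda$ be given by Proposition \ref{prop:pesin} for the $\ve$ of Theorem \ref{thm:coding}, and let $B$ be as in (ii). Draw $(\omega_i)_{i\ge0}$ and $(\omega_i')_{i\ge0}$ independently with law $\hat\mu_0$. Then generate the symbols at times $-1,-2,\dots$ according to $G$. At each step we draw the two new symbols independently if the latest two differ, and by a maximal coupling if they agree. Both $\omega$ and $\omega'$ have law $\hat\mu_0$, and $\omega'$ is independent of $(\omega_i)_{i\ge0}$. So it suffices to show that
\begin{equation}\label{eq:disagree}
\Pb(\omega_{-i}\ne\omega_{-i}'\text{ for some }i\ge n)=O(\rho_n).
\end{equation}

Call $i\ge0$ a \emph{meeting time} if $\omega_{-i}$ and $\omega_{-i}'$ both lie in $B$. The two symbols are in the same cyclic class, and $B$ is finite. By irreducibility and (iii) there is $N\geq 1$ such that, conditionally on everything generated up to a meeting time $i$, the symbols agree at some step in $[i,i+N]$ with probability bounded away from zero. By (iii) again, after $k+1$ consecutive agreements the next symbols agree with probability at least $e^{-C\theta^k}$. Let
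\[
D:=\inf\{k\ge N\;:\;\omega_{-i-k}\ne\omega_{-i-k}'\}.
\]
Conditionally on everything generated up to step $i$, it follows that $\Pb(D=\infty)$ is bounded away from zero and $\Pb(D=k)\le C\theta^k$. Hence there are uniform constants $\kappa>0$ and $\vartheta<1$ such that the conditional expectation of $e^{\kappa D}\mathbf 1_{D<\infty}$ is at most $\vartheta$.

We start an attempt at the first meeting time. If an attempt started at $i$ has $D<\infty$, we say that it fails, and we start a new one at the first meeting time not less than $i+D$. Let $D_*$ be the sum of the values of $D$ over the failed attempts. Then $\mathbb E\,e^{\kappa D_*}\le\sum_{k\ge0}\vartheta^k<\infty$.

Suppose that the sequences disagree at some step $i\ge n+N$. Then all the attempts started before $n$ fail, so $D_*$ is at least the number of meeting times in $[0,n)$. We apply Proposition \ref{prop:pesin} and (ii) to each sequence separately. They show that this number is at least $n/2$, except with probability $O(\rho_n)$. Since $\Pb(D_*\ge n/2)\le Ce^{-\kappa n/2}$, we obtain \eqref{eq:disagree}.
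\end{proof}

We can now prove the upper bounds. Write $x_j:=T^j\pi\omega$. Under $\hat\mu_0$ this is the orbit of a point with law $\mu$.

\begin{proof}[Proof of {\rm(a)}$\Rightarrow${\rm(c)}]
By (i), for $j\le0$ the symbols $(\omega_i)_{i\le n/3}$ determine $x_j$ up to a distance $C\theta^{n/3+|j|}$. The partition $\Pa$ is tame and $\mu\le Cm$. So the probability that some $x_j$, $j\le0$, is that close to the boundary of an atom is $O(\theta^{n/3})$. Outside this event the whole past itinerary agrees with a function of $(\omega_i)_{i\le n/3}$. Likewise, outside an event of probability $O(\theta^{n/3})$, the itinerary from time $n$ on agrees with a function of $(\omega_i)_{i\ge2n/3}$. Lemma \ref{lem:coupling} gives $\beta_\Pa(n)=O(\rho_n)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:cor} and of Corollary \ref{cor:clt}]
By (i), $f(x_0)$ is within $C\theta^{\gamma n/3}\|f\|_{C^\gamma}$ of a function of $(\omega_i)_{|i|\le n/3}$ that is bounded by $\|f\|_\infty$. The same holds for $g(x_n)$ with the symbols $(\omega_i)_{|i-n|\le n/3}$. So \eqref{eq:cor} follows from Lemma \ref{lem:coupling}.

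For the corollary we use Ibragimov's theorem \cite[Theorem 18.6.3]{IL}. It gives the central limit theorem for a bounded function of a stationary process with summable strong mixing coefficients, provided the $L^1$ errors in approximating the function by its conditional expectations on the coordinates in $[-k,k]$ are summable. We apply it to $S_{p_0}f\circ\pi$ and to the process of the blocks of $p_0$ symbols, which is stationary under $\hat\mu_0$.
\end{proof}

\section{Lower bound}
\label{sec:lower}

We no longer assume (a). The idea is that an orbit segment with too little expansion lies in an atom of abnormally large area. There are few such atoms, and fast mixing forbids few atoms from carrying much measure.

\begin{lem}\label{lem:words}
Let $\Pa$ be a finite partition with $\beta_\Pa(n)=O(\rho_n)$, and let $h:=h_\mu(T,\Pa)$. Let $H_n(\ve)$ be one of the following quantities:
\begin{enumerate}[\rm(1)]
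\item $\mu\{S_n\psi>(\mu(\psi)+\ve)n\}$, where $\psi$ is constant on the atoms of $\Pa$;
\item the largest measure of a union of at most $e^{(h-\ve)n}$ atoms of $\Pa_0^{n-1}$.
\end{enumerate}
For each $\ve>0$ there are $C,\theta>0$ such that $H_n(\ve)\le C\beta_\Pa(\lfloor\theta n\rfloor)+o(\rho_n)$.
\end{lem}
\begin{proof}
In case (2) we may assume $\ve\le h$. Let $\vartheta>0$ be small, depending on $\ve$. Given $K\le(\ln n)^2+1$, set $n':=\lfloor n/K\rfloor$, $n'':=\lceil\vartheta n'\rceil$ and $k:=n'-n''$. Consider the $K$ words of length $k$ that the itinerary shows starting at the times $0,n',\dots,(K-1)n'$. Their joint law is within $K\beta_\Pa(n'')$ of the product law in total variation.

In case (1), call a word bad if on it $S_k\psi>(\mu(\psi)+\ve/4)k$. In case (2), call it bad if its measure exceeds $e^{-(h-\ve/4)k}$. In both cases the bad words have total measure at most $H_k(\ve/4)$.

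Suppose that fewer than $\vartheta K$ of the $K$ words are bad, that $\vartheta$ is small and that $n$ is large. In case (1) this forces $S_n\psi\le(\mu(\psi)+\ve)n$. In case (2) the $K$-tuple has product measure at most $e^{-(h-\ve/2)n}$. So all the tuples of this kind coming from $e^{(h-\ve)n}$ given atoms have total product measure at most $e^{-\ve n/2}$. In both cases
\[
H_n(\ve)\le K\beta_\Pa(n'')+e^{-\ve n/2}+2^KH_k(\ve/4)^{\vartheta K}.
\]
By the theorems of Birkhoff and of Shannon--McMillan--Breiman, $H_k(\ve/4)\to0$. Taking $K=\lceil(\ln n)^2\rceil$ we get $H_n(\ve)=O(n^{-2\alpha/3})$, for every $\ve>0$. Now take $K=\lceil2/\vartheta\rceil$ instead. The last term becomes $O(n^{-4\alpha/3})=o(\rho_n)$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:ball}
Let $c\in(0,\lambda)$ and $\ve:=(\lambda-c)/64$. Let $k$ be large, and suppose that $\ell_{2k}(T^{-k}x)\le2ck$ and
\begin{equation}\label{eq:upper}
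\ell_{j-i}(T^ix)\le\lambda(j-i)+\ve k\qquad(-k\le i\le j\le k).
\end{equation}
Then
\[
m\{y\;:\;d(T^jy,T^jx)<e^{-\ve k}\text{ for all }|j|\le k\}\ge e^{-(2\lambda-4\ve)k}.
\]
\end{lem}
\begin{proof}
Let $A:=D_xT^k$ and $B:=D_xT^{-k}$. The form $A^*A+B^*B$ has determinant at most $4\|AB^{-1}\|^2\le4e^{4ck}$. So there is a unit vector $v$ with $|Av|,|Bv|\le2e^{ck}$. We treat the times $0\le j\le k$; the negative ones are symmetric. Set $v_j:=D_xT^jv$. Applying \eqref{eq:upper} from time $0$ and from time $k$,
\[
|v_j|\le e^{\ve k}\min\{e^{\lambda j},\,2e^{ck+\lambda(k-j)}\}\le2e^{(\lambda-31\ve)k}.
\]
Multiplying the bounds $|v_j|\le e^{\lambda j+\ve k}$ and $|v_j|\le2e^{(\lambda-31\ve)k}$ gives $|v_j|^2\le2e^{\lambda(j+k)-30\ve k}$.

Let $y:=\exp_x(sv+s'v^\perp)$, with $|s|\le e^{-(\lambda-8\ve)k}$ and $|s'|\le e^{-(\lambda+4\ve)k}$. Write $T^jy=\exp_{T^jx}\xi_j$. We prove by induction that
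\begin{equation}\label{eq:induct}
|\xi_j-sv_j|\le2e^{\lambda(j-k)-3\ve k}.
\end{equation}
This is clear for $j=0$. Since $s^2|v_j|^2\le2e^{\lambda(j-k)-14\ve k}$, the bound \eqref{eq:induct} implies $|\xi_j|^2\le Ce^{\lambda(j-k)-6\ve k}$. Now $\xi_{i+1}=DT\,\xi_i+O(|\xi_i|^2)$. So, if \eqref{eq:induct} holds before time $j$, then by \eqref{eq:upper}
\[
|\xi_j-sv_j|\le e^{\lambda j+\ve k}|s'|+C\sum_{i<j}e^{\lambda(j-i)+\ve k}|\xi_i|^2\le e^{\lambda(j-k)-3\ve k}(1+Cke^{-2\ve k}).
\]
This closes the induction for large $k$. In particular $|\xi_j|\le Ce^{-3\ve k}<e^{-\ve k}$. The rectangle of the pairs $(s,s')$ has area $4e^{-(2\lambda-4\ve)k}$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:lower}
Let $c\in(0,\lambda)$, and let $\Pa$ be a tame partition whose diameter is small enough, depending on $c$. If $\beta_\Pa(n)=O(\rho_n)$ for some rate $\rho_n$, then there are $C,\theta>0$ such that
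\[
\mu(\St_n(c))\le C\beta_\Pa(\lfloor\theta n\rfloor)+o(\rho_n).
\]
\end{prop}
\begin{proof}
Increasing $c$ slightly, it suffices to treat $n=2k$. Let $\ve$ be as in Lemma \ref{lem:ball}, and choose $L$ with $\mu(\ell_L)<(\lambda+\ve/8)L$. Let $\psi$ be equal, on each atom of $\Pa$, to the supremum of $\ell_L/L$ on that atom. If the diameter of $\Pa$ is small, then $\mu(\psi)<\lambda+\ve/8$. Since $\mu$ has entropy $\lambda$, we also have $h_\mu(T,\Pa)>\lambda-\ve$.

Cover $[-k,k]$ by boundedly many consecutive blocks of length $k':=\lfloor\ve k/(8R)\rfloor$. If the sum of $\psi$ over each block is at most $(\lambda+\ve/4)k'$, then \eqref{eq:basic} gives \eqref{eq:upper} for large $k$. By Lemma \ref{lem:words}(1), the set where \eqref{eq:upper} fails therefore obeys a bound of the required form. We also discard the points $x$ such that some $T^jx$, $|j|\le k$, is within $e^{-\ve k}$ of the boundary of an atom. They have measure $O(ke^{-\ve k})$.

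By Lemma \ref{lem:ball}, each remaining point of $T^k\St_{2k}(c)$ lies in an atom of $\Pa_{-k}^k$ of area at least $e^{-(2\lambda-4\ve)k}$. There are at most $e^{(\lambda-2\ve)(2k+1)}$ such atoms. We conclude by Lemma \ref{lem:words}(2).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
We have proved that (a) implies (b) and (c). Clearly (b) implies (a), and Proposition \ref{prop:lower} shows that (c) implies (a). Let $c\in(0,\lambda)$ and let $\Pa$ be as in that proposition. For each $\alpha>0$ we have $\beta_\Pa(n)=O(n^{-\alpha})$ if and only if $\mu(\St_n(c))=O(n^{-\alpha})$. This is \eqref{eq:exponents}.

If $\mu(\St_n(c))\asymp\rho_n$, then $\beta_\Pa(n)=O(\rho_n)$, and Proposition \ref{prop:lower} gives $\beta_\Pa(\lfloor\theta n\rfloor)\ge C^{-1}\rho_n$ for large $n$. Since $\beta_\Pa$ is monotone and $\rho_n$ is regularly varying, $\beta_\Pa(n)\asymp\rho_n$.
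\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:cor}]
Assume \eqref{eq:cor} and fix $c\in(0,\kappa/4)$. As $\mu$ is not a point mass, by compactness there are finitely many smooth functions $g_i$ with $\mu(g_i)=0$ and $\max_ig_i\ge1$ everywhere. Let $V_i$ be the set of the points $x$ with $\max_{k\le n}\ell_k(x)\le cn$ and $g_i(T^nx)\ge1$.

Along the orbit of a point $x\in V_i$, the derivative over any subinterval of $[0,n]$ has norm at most $e^{2cn}$. Suppose that $t:=d(x,y)\le e^{-4cn}$ and that $n$ is large. An induction like the one in Lemma \ref{lem:ball} gives
\[
d(T^jx,T^jy)\le e^{cn}t+Cne^{2cn}(2e^{cn}t)^2\le2e^{cn}t\qquad(0\le j\le n).
\]
Therefore $g_i\circ T^n\ge0$ on the support of $f_i:=(1-e^{4cn}d(\cdot,V_i))_+$. It follows that
\[
\mu(V_i)\le\mu(f_i\cdot g_i\circ T^n)=\Cor_n(f_i,g_i)\le C\rho_n+Ce^{(4c-\kappa)n}.
\]
Summing over $i$ concludes the proof.
\end{proof}

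\begin{rem}\label{rem:open}
Theorem \ref{thm:main} reduces the rate of mixing to the estimate of an area, but it does not compute that area. For the standard map, and near critical invariant circles in general, this remains the main problem. Three further questions are not settled here. First, the converse in Theorem \ref{thm:cor} involves $\max_{k\le n}\ell_k$ and uses observables that depend on $n$. We do not know whether orbits that expand and then contract again, after passing near a tangency, can slow down the weak Bernoulli rate without affecting the correlations of fixed smooth observables. Second, the induction \eqref{eq:recursion} reaches every polynomial rate but not the exponential ones. Third, the question on higher dimensional symplectic maps raised in \cite{LM} would require an analogue of Lemma \ref{lem:block} for discs and a substitute for the uniqueness statement {\rm(U)}.
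\end{rem}

\end{document}
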